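\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\title{Period and Index Along Abelian Fibrations}
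\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that, away from finitely many primes, the period-index conjecture for unramified Brauer classes passes from the base of an abelian fibration to its total space. There is no restriction on the dimensions or on the singular fibers. Granting the existence of good minimal models, we use this to reduce the conjecture, for almost all primes, to varieties of general type, abelian varieties, and primitive symplectic varieties. We also obtain the expected bound, away from explicit primes, for abelian varieties over finite, local, and global fields.
\end{abstract}
\maketitle

\section*{Introduction}
This paper concerns the period-index problem on varieties that are fibered in abelian varieties. Let $X$ be a smooth projective complex variety of positive dimension. The period-index conjecture, which goes back to a question of Colliot-Th\'el\`ene (see \cite{CT02}, \cite{dJP22}), predicts that $\ind(\alpha)$ divides $\per(\alpha)^{\dim X-1}$ for $\alpha\in\Br(X)$. We study it for almost all primes. Let $e(X)$ be the least integer $e\ge 0$ for which there exists $N\geq 1$ such that
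$$\ind(\alpha)\mid\per(\alpha)^e\quad\text{for all }\alpha\in\Br(X)\text{ of period prime to }N.$$
The expected inequality is $e(X)\le\dim X-1$. It holds for surfaces by \cite{dJ04} and for abelian threefolds by \cite{HP24}. Our main theorem shows that it ascends along every abelian fibration.

\begin{thmx}[Theorem \ref{t: ascent}]\label{i: ascent}
Let $f:X\dashrightarrow S$ be a dominant rational map of smooth projective complex varieties whose geometric generic fiber is birational to an abelian variety of dimension $g$. There is an integer $N\geq 1$ such that, for every $\alpha\in\Br(X)$ of period $n$ prime to $N$, there exists $\beta\in\Br(S)[n]$ with
$$\ind(\alpha-f^*\beta)\mid n^g.$$
In particular, $e(X)\le g+e(S)$.
\end{thmx}

Thus the expected inequality holds for every tower of abelian fibrations over a curve, a surface, or a positive-dimensional variety without holomorphic $2$-forms (Corollary \ref{c: towers}). An equivariant form of Theorem \ref{i: ascent} lets us treat other fibers of Kodaira dimension zero, and this leads to

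\begin{thmx}[Theorem \ref{t: reduction}]\label{i: reduction}
Assume that non-uniruled smooth projective complex varieties of dimension at most $d$ have good minimal models. Suppose that, in dimensions $1,\dots,d$, the inequality $e(X)\le\dim X-1$ holds for
\begin{enumerate}
\item varieties of general type,
\item abelian varieties,
\item resolutions of primitive symplectic varieties.
\end{enumerate}
Then it holds for all smooth projective complex varieties of these dimensions.
\end{thmx}

In low dimensions the argument gives unconditional results. For example, the inequality holds for all fourfolds of Kodaira dimension $1$ or $2$, and for all fivefolds of Kodaira dimension $2$ (Corollary \ref{c: low}). The construction behind these theorems works over any field.

\begin{thmx}[Theorem \ref{t: field}]\label{i: field}
Let $Y$ be a torsor under a $g$-dimensional abelian variety over a field $K$, and let $L$ be an ample line bundle on $Y$. Let $\alpha\in\Br(Y)$ have period $n$, where $n$ is invertible in $K$ and prime to $2(L^g)$. Then $\ind(\alpha-\beta)\mid n^g$ for some $\beta\in\Br(K)[n]$. In particular, $\ind(\alpha)$ divides $n^g$ if $K$ is finite, and $n^{g+1}$ if $K$ is local or global.
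\end{thmx}

Here is an outline of the argument. Let $Y$ be the torsor birational to the generic fiber of $f$. We lift $\alpha$ to $H^2(Y,\mu_n)$ and add a multiple of $c_1(L)$, which does not change $\alpha$, so that the associated alternating pairing becomes non-degenerate. The fundamental group of $Y$ then acts on a finite Heisenberg group, and this produces an Azumaya algebra of degree $n^g$ on $Y$. Its class differs from $\alpha$ by a class from the function field of $S$.

The main point is that this last class is unramified on $S$, even along the discriminant of $f$. This is what allows us to iterate, and to work over bases of any dimension. We use the N\'eron model to show that inertia acts on the Heisenberg algebra with nonzero trace, and a nonzero trace forces the residue to vanish (see Proposition \ref{p: unramified}).

We do not prove the conjecture for the three classes in Theorem \ref{i: reduction}, and we make no claim at the excluded primes.

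\subsection*{Relationship with earlier work}
The finiteness of $e(X)$ was proved by de Jong and Perry under the Lefschetz standard conjecture in degree two \cite{dJP22}, and by Huybrechts and Mattei in general \cite{HM25}. The closest predecessor of Theorem \ref{i: ascent} is Huybrechts's bound $e(X)\le\frac12\dim X$ for hyperk\"ahler manifolds with a Lagrangian fibration \cite{Huy24}. In that situation $e(S)=0$, so Theorem \ref{i: ascent} recovers this inequality.

Over $\C$, Azumaya algebras on abelian varieties were constructed from Heisenberg groups by Elencwajg and Narasimhan \cite{EN83}, and Brion classified irreducible homogeneous projective bundles by finite groups with a non-degenerate alternating pairing \cite{Bri13}. This covers the case where $S$ is a point. Over other fields, the Brauer classes of theta groups were used by O'Neil \cite{ON02} and Clark \cite{Cla04} to bound indices of torsors. Theorem \ref{i: field} uses the same kind of obstruction, but it also applies to classes that survive over the algebraic closure. The device of adding multiples of a polarization to reach a transverse position is used for Lagrangian abelian subvarieties in \cite[Lemma 2.2.7]{Pol12} and \cite[Section 4]{Lan26}; Lemma \ref{l: lift} is a version modulo $\ell$. The trace computation in Proposition \ref{p: unramified} is a variant of Howe's computation for the Weil representation \cite{How73}.

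\subsection*{Notation and Conventions}
The period of a Brauer class is its order. Its index is the degree of the division algebra representing it over the function field. A \emph{fibration} is a dominant rational map with geometrically irreducible generic fiber. We write $e(W)$ for the value of $e$ on a resolution of a singular variety $W$. If a finite group $G$ acts on $\C(X)$ over $\C$, then $X/G$ denotes a smooth projective model of $\C(X)^G$. A \emph{quasi-\'etale cover} is a finite surjection of normal varieties that is \'etale in codimension one. ``Almost all'' means all but finitely many.

\section{Preliminaries}
We use the following standard facts, for which we refer to \cite{CTS21}. The index of $\alpha+\alpha'$ divides $\ind(\alpha)\ind(\alpha')$. Period and index are multiplicative over the primary decomposition of a class. A field extension replaces the index by one of its divisors, and a finite extension of degree prime to $\ell$ preserves the index of an $\ell$-primary class. For a smooth variety in characteristic zero, the Brauer group is the group of classes over the function field whose residues along all prime divisors vanish.

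Let $X$ be a smooth projective complex variety. Put
$$T(X)_\Z=H^2(X,\Z)/\mathrm{NS}(X),\qquad T(X)=T(X)_\Z\otimes\Q.$$
The exponential sequence gives an exact sequence
$$0\to T(X)/T(X)_\Z\to\Br(X)\to H^3(X,\Z)_{\mathrm{tors}}\to0.$$
Its terms are birational invariants, and they are contravariant for dominant rational maps. The Hodge structure $T(X)$ is semisimple and contains no nonzero Hodge class. Hence a sub-Hodge structure of $T(X)$ is determined by its $(2,0)$-part, and pullback by a dominant rational map is injective on $T$. Traces of holomorphic forms under generically finite maps are holomorphic, so $T(X/G)=T(X)^G$ for a finite group $G$ acting on $\C(X)$.

\begin{defn}
For a subspace $P\subset T(X)$, let $e(X,P)\in\Z_{\ge0}\cup\{\infty\}$ be the least $e$ with the following property: for almost all primes $\ell$, every $\ell$-primary class $\alpha$ in the image of $P\to\Br(X)$ satisfies $\ind(\alpha)\mid\per(\alpha)^e$.
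\end{defn}

By the exact sequence above, $e(X)=e(X,T(X))$. In particular $e(X)=0$ if $H^{2,0}(X)=0$.

\begin{lem}\label{l: exponents}
Let $P,P'\subset T(X)$ be subspaces.
\begin{enumerate}
\item We have $e(X,P+P')\le e(X,P)+e(X,P')$.
\item If $f:Y\dashrightarrow X$ is dominant, then $e(Y,f^*P)\le e(X,P)$, with equality if $f$ is generically finite.
\item If a finite group $G$ acts on $\C(X)$, then $e(X/G)=e(X,T(X)^G)$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $P_\Z=P\cap T(X)_\Z$. The $n$-torsion in the image of $P$ is $\frac1nP_\Z/P_\Z$. The lattice $P_\Z+P'_\Z$ has finite index in $(P+P')_\Z$. If $n$ is prime to this index, every $n$-torsion class coming from $P+P'$ is a sum of $n$-torsion classes coming from $P$ and $P'$. This proves (1). Similarly, $f^*P_\Z$ has finite index in $(f^*P)_\Z$. So for almost all $\ell$, pullback identifies the $\ell$-primary classes coming from $P$ with those coming from $f^*P$. This proves (2), and (3) is a special case of (2).
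\end{proof}

\begin{lem}\label{l: regular}
Let $f:X\to S$ be a morphism of smooth projective complex varieties which is a fibration, and suppose that its general fiber $F$ satisfies $H^{1,0}(F)=0$. Then every holomorphic $2$-form on $X$ that vanishes on the general fiber is pulled back from $S$. If moreover $H^{2,0}(F)=0$, then $e(X)\le e(S)$.
\end{lem}
\begin{proof}
Over a dense open subset $S^\circ\subset S$ where $f$ is smooth, $\Omega^2_X$ has a filtration with graded pieces
$$f^*\Omega^2_S,\qquad f^*\Omega^1_S\otimes\Omega^1_{X/S},\qquad\Omega^2_{X/S}.$$
The middle piece has zero direct image. So a form vanishing on the general fiber equals $f^*\eta$ for a form $\eta$ on $S^\circ$. Restricting to a resolution of a multisection and taking the trace shows that $\eta$ extends to $S$. If $H^{2,0}(F)=0$, it follows that $T(X)=f^*T(S)$, and Lemma \ref{l: exponents}(2) applies.
\end{proof}

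\section{Heisenberg Algebras}\label{s: heis}
In this section $K$ is any field, $K^s$ is a separable closure, and $\Gamma=\Gal(K^s/K)$. Let $Y$ be a torsor under an abelian variety $A$ of dimension $g$, and let $L$ be an ample line bundle on $Y$. Fix a prime $\ell$ which is invertible in $K$ and does not divide $2(L^g)$, and let $n$ be a power of $\ell$.

Since $g!$ divides $(L^g)$, we have $\ell>g$. Moreover, $Y$ has a closed point of degree prime to $\ell$. By restriction and corestriction, $\Br(K)\to\Br(Y)$ is therefore injective on $\ell$-primary classes, and we treat it as an inclusion on them. We write $[c]\in\Br(Y)$ for the image of $c\in H^2(Y,\mu_n)$.

\subsection{Non-Degenerate Lifts}
Consider the sequence of \'etale fundamental groups
$$1\to\Lambda\to\Pi\to\Gamma\to1,\qquad\Pi=\pi_1(Y),\quad\Lambda=\pi_1(Y_{K^s}).$$
The group $\Lambda$ is abelian and torsion free, and $H:=\Lambda/n\Lambda$ is identified with $A(K^s)[n]$. Every connected finite \'etale cover of $Y_{K^s}$ is an abelian variety, on which multiplication by $n$ kills $H^1(-,\mu_n)$ and $H^2(-,\mu_n)$. The Hochschild--Serre spectral sequence therefore gives $H^2(Y,\mu_n)=H^2(\Pi,\mu_n)$.

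So a class $c\in H^2(Y,\mu_n)$ determines an extension of profinite groups
$$1\to\mu_n\to\tilde\Pi\to\Pi\to1.$$
The preimage $\tilde\Lambda$ of $\Lambda$ is a central extension. Its commutator is an alternating pairing $H\times H\to\mu_n$, namely the one corresponding to the image of $c$ in $H^2(Y_{K^s},\mu_n)=\mathrm{Hom}(\wedge^2H,\mu_n)$. We call $c$ \emph{non-degenerate} if this pairing is.

\begin{lem}\label{l: lift}
For every $c_0\in H^2(Y,\mu_n)$ there is an integer $t$ such that $c_0+t\,c_1(L)$ is non-degenerate. In particular, every element of $\Br(Y)[n]$ has a non-degenerate lift.
\end{lem}
\begin{proof}
Let $x$ and $\lambda$ be the images of $c_0$ and $c_1(L)$ in $H^2(Y_{K^s},\mu_\ell)$. Non-degeneracy can be tested modulo $\ell$. Since $\ell>g$, the class $c_0+t\,c_1(L)$ is non-degenerate exactly when $(x+t\lambda)^g\ne0$. This is a polynomial in $t$ over $\mathbb{F}_\ell$ of degree $g<\ell$, with leading coefficient $(L^g)\neq0$. So it is nonzero for some $t$. The last assertion follows from the Kummer sequence.
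\end{proof}

\subsection{The Algebra of a Non-Degenerate Class}
Let $c$ be non-degenerate. In $\tilde\Lambda$ the elements $(xy)^n$ and $x^ny^n$ differ by the $\binom n2$-th power of a commutator. As $n$ is odd, $x\mapsto x^n$ is a homomorphism. Its image is closed and normal in $\tilde\Pi$, maps onto $n\Lambda$, and meets $\mu_n$ trivially. The quotient of $\tilde\Lambda$ by this image is a finite group $\tilde H$ of exponent $n$, which fits into a central extension
$$1\to\mu_n\to\tilde H\to H\to0.$$
Let $D$ be the quotient of the group algebra $K^s[\tilde H]$ obtained by identifying the subgroup $\mu_n$ with the scalars $\mu_n\subset K^s$. Lifts of the elements of $H$ form a basis of $D$. The algebra $D$ is semisimple by Maschke's theorem, and its center is $K^s$ by non-degeneracy. Hence $D=\End(V)$ with $\dim V=n^g$.

Conjugation gives a continuous action of $\Pi$ on $\tilde H$ which extends the Galois action on $\mu_n$. Thus $\Pi$ acts semilinearly on $D$. Descent from the universal cover of $Y$ gives an Azumaya algebra $\A_c$ of degree $n^g$ on $Y$. The construction has three properties that we will need.
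\begin{enumerate}
\item The isomorphism class of $\A_c$ depends only on $c$. Its formation commutes with extensions of $K$, and with automorphisms of $Y$ lying over automorphisms of $K$.
\item Adding to $c$ a class from $H^2(K,\mu_n)$ does not change $\A_c$. Indeed, it changes neither $\tilde\Lambda$ nor the action of $\Pi$ on it.
\item Choose semilinear automorphisms $\rho(\gamma)$ of $V$, for $\gamma\in\Pi$, which induce the action on $D$ and depend continuously on $\gamma$. Then $\rho(\gamma)\rho(\gamma')=o(\gamma,\gamma')\rho(\gamma\gamma')$ for a scalar cocycle $o$, and $[\A_c]$ is the image of $o$ under $H^2(\Pi,K^{s\times})\to\Br(Y)$.
\end{enumerate}
The last property is the usual description of the class of an Azumaya algebra, and it fixes our sign convention.

\begin{prop}\label{p: constant}
There is a unique class $\beta(c)\in\Br(K)[n]$ such that
$$[\A_c]=[c]-\beta(c).$$
\end{prop}
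\begin{proof}
Only existence needs proof. The class $[c]-[\A_c]$ is $\ell$-primary. By corestriction, we may therefore replace $K$ by a finite extension of degree prime to $\ell$. So assume that $Y$ has a rational point, and write $\Pi=\Lambda\rtimes\Gamma$. By property (2), we may assume that $c$ vanishes at this point, so that $\tilde\Pi=\tilde\Lambda\rtimes\Gamma$. After a further extension of degree prime to $\ell$, the group $\Gamma$ acts on $\tilde H$ through an $\ell$-group.

There is a $\Gamma$-stable subgroup $M\subset H$ with $M=M^\perp$. To see this, let $M$ be maximal among $\Gamma$-stable isotropic subgroups. If $M^\perp/M$ were nonzero, it would contain a nonzero fixed element, and adjoining this element would enlarge $M$.

The preimage $\tilde M$ of $M$ is abelian of exponent $n$. It has $|M|=n^g$ characters which restrict to the identity on $\mu_n$, and $\tilde H$ permutes them transitively with stabilizer $\tilde M$. Hence $V$ is the direct sum of the corresponding $n^g$ eigenlines. Let $v$ be a nonzero vector in one of them, and put $\Omega=\tilde Hv$. Then $\Omega$ meets each eigenline in a single $\mu_n$-orbit.

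For $\gamma\in\Gamma$, the map $\rho(\gamma)$ permutes the eigenlines. Rescale it so that $\rho(\gamma)v\in\Omega$. These choices can be made over a finite Galois extension of $K$, and hence continuously. Since $\rho(\gamma)$ normalizes $\tilde H$, it preserves $\Omega$. The resulting cocycle $o_0$ on $\Gamma$ therefore takes values in $\mu_n$.

Finally, choose a continuous set-theoretic section $\lambda\mapsto\tilde\lambda$ of $\tilde\Lambda\to\Lambda$, and put $\rho(\lambda\gamma)=\tilde\lambda\rho(\gamma)$, where $\tilde\lambda$ acts through $D$. We have
$$\rho(\lambda\gamma)\rho(\lambda'\gamma')=\tilde\lambda\,\gamma(\tilde\lambda')\,o_0(\gamma,\gamma')\,\rho(\gamma\gamma').$$
So the cocycle of $\rho$ on $\Pi$ is the product of a cocycle of the extension $\tilde\Pi$ with the inflation of $o_0$. By property (3), $[\A_c]=[c]+[o_0]$, and $[o_0]\in\Br(K)$ is killed by $n$.
\end{proof}

\begin{thm}\label{t: field}
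Let $\alpha\in\Br(Y)$ have period $m$, where $m$ is invertible in $K$ and prime to $2(L^g)$. Then $\ind(\alpha-\beta)\mid m^g$ for some $\beta\in\Br(K)[m]$. In particular, if every element of $\Br(K)[m]$ has index dividing $m^b$, then
$$\ind(\alpha)\mid m^{g+b}.$$
\end{thm}
\begin{proof}
By primary decomposition we may assume that $m=n$ is a prime power. Choose a non-degenerate lift $c$ of $\alpha$ by Lemma \ref{l: lift}. Then $\alpha-\beta(c)$ is represented by $\A_c$, which has degree $n^g$.
\end{proof}

One may take $b=0$ for finite fields, and $b=1$ for local and global fields by class field theory. This gives Theorem \ref{i: field}.

\section{Abelian Fibrations}
\subsection{Vanishing of Residues}
Let $R$ be a discrete valuation ring containing $\C$, with fraction field $K$, residue field $k$, and uniformizer $\pi$. We use the notation of Section \ref{s: heis} with $Y=A$. Let $\mathscr N$ be the N\'eron model of $A$ (see \cite{BLR90}), let $\mathscr N^0$ be its identity component, and let $\mathscr N^0_k$ be the special fiber of $\mathscr N^0$. The generic point of $\mathscr N^0_k$ defines a discrete valuation of $K(A)$ with uniformizer $\pi$. Let $E$ be the completion of $K(A)$ for this valuation, with valuation ring $\OO_E$ and residue field $k_E=k(\mathscr N^0_k)$.

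\begin{prop}\label{p: unramified}
Assume that $\ell$ does not divide the order of the component group of $\mathscr N_{\bar k}$. Let $c\in H^2(A,\mu_n)$ be non-degenerate, and suppose that $[c]_E\in\Br(\OO_E)$. Then the residue of $\beta(c)$ at $R$ is zero.
\end{prop}
\begin{proof}
Write $E=k_E((\pi))$ with $\C\subset k_E$. The absolute Galois group of $E$ is then a direct product
$$\Delta=I\times\Delta',$$
where $I\simeq\hat\Z$ is the inertia group and $\Delta'$ is the absolute Galois group of $k_E$. Let $\tau$ be a topological generator of $I$. The map $\Spec E\to A$ induces a homomorphism $\Delta\to\Pi$, so $\Delta$ acts on $\tilde H$ and on $H$. The kernel $\Delta_0$ of $\Delta\to\Gamma$ maps to $\Lambda$, and hence to $H$.

\emph{Step 1: the image of $\Delta_0$ in $H$ is the fixed subgroup $H^\tau$.} Let $R^{sh}\subset K^{sh}\subset K^s$ be the strict henselization determined by our choices and its fraction field. We have $K^s=K^{sh}(\pi^{1/\infty})$, so the image of $\tau$ topologically generates $\Gal(K^s/K^{sh})$. The N\'eron property, the assumption on $\ell$, and Hensel's lemma give
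$$H^\tau=A(K^{sh})[n]=\mathscr N^0(R^{sh})[n]=\mathscr N^0(\bar k)[n].$$
The field $E_1=EK^{sh}$ is an unramified algebraic extension of $E$. Its valuation ring $\OO_1$ is henselian, and its residue field is the function field of $\mathscr N^0_{\bar k}$. Pull back the \'etale map $[n]:\mathscr N^0\to\mathscr N^0$ along $\Spec\OO_1\to\mathscr N^0$. The special fiber of the result is the generic fiber of the isogeny $[n]$ of the connected group $\mathscr N^0_{\bar k}$. It is thus a connected $H^\tau$-torsor. Since $\OO_1$ is henselian, it lifts to a connected component which is a finite \'etale $H^\tau$-torsor over $\OO_1$. The generic fiber of this component is an unramified field extension of $E_1$, so it remains a field over the totally ramified extension $EK^s$.

We have shown that the $H$-torsor $[n]:A\to A$, pulled back to $EK^s$, has a connected component which is an $H^\tau$-torsor. Its monodromy homomorphism is $\Delta_0\to H$, and Step 1 follows.

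\emph{Step 2: $\tau$ fixes every element of $\tilde H$ lying over $H^\tau$.} We have $H^2(\Delta,\mu_n)=\Br(E)[n]$ and $\Br(\OO_E)=\Br(k_E)$. So the assumption on $c$ says that its pullback to $\Delta$ is inflated from $\Delta'$. The pullback of $\tilde\Pi$ to $\Delta$ is therefore a direct product $I\times\tilde\Delta'$. In particular, $\tau$ has a lift which commutes with all lifts of elements of $\Delta_0$. Now apply Step 1.

\emph{Step 3: $[\A_c]_E$ lies in $\Br(\OO_E)$.} Since $\mu_n\subset\C$, we have $D=D_\C\otimes_\C K^s$, where $D_\C=\End(V_\C)$ is the corresponding quotient of $\C[\tilde H]$. The action of $\Delta$ on $D_\C$ is a homomorphism $\Delta\to\mathrm{PGL}(V_\C)$ with finite image. Let $U\in\mathrm{GL}(V_\C)$ be a lift of finite order of the image of $\tau$. The action of $\tau$ on $D_\C$ is monomial in the basis given by lifts of elements of $H$. By Step 2,
$$\tr(U)\tr(U^{-1})=\tr(\tau\mid D_\C)=|H^\tau|\neq0.$$
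Choose lifts $\rho(\delta)\in\mathrm{GL}(V_\C)$ for $\delta\in\Delta'$ in a locally constant way. Since $\delta$ commutes with $\tau$, the operator $\rho(\delta)U\rho(\delta)^{-1}$ is a scalar multiple of $U$. Comparing traces shows that the scalar is $1$. So the lifts $\rho(\tau^i\delta)=U^i\rho(\delta)$ have a cocycle which is inflated from $\Delta'$ and takes values in $\C^\times$. This cocycle represents $[\A_c]_E$, which therefore comes from $\Br(k_E)=\Br(\OO_E)$.

It follows that $\beta(c)_E=[c]_E-[\A_c]_E$ has zero residue. Since $\pi$ is a uniformizer of $E$, this residue is the image of the residue of $\beta(c)$ under
$$H^1(k,\Q/\Z)\to H^1(k_E,\Q/\Z).$$
This map is injective because $\mathscr N^0_k$ is geometrically integral.
\end{proof}

\subsection{Ascent}
We now prove Theorem \ref{i: ascent}, together with the equivariant refinement needed in the next section.

\begin{thm}\label{t: ascent}
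Let $f:X\dashrightarrow S$ be a fibration of smooth projective complex varieties whose geometric generic fiber is birational to an abelian variety of dimension $g$. Let $G$ be a finite group acting on $\C(X)$ and preserving $\C(S)$. There is an integer $N\ge1$ with the following property. For every $\alpha\in\Br(X)^G$ of period $n$ prime to $N$, there exists $\beta\in\Br(S)^G[n]$ with $\ind(\alpha-f^*\beta)\mid n^g$. Consequently,
$$e(X/G)\le g+e(S/G).$$
\end{thm}
\begin{proof}
We may assume that $f$ is a morphism. Let $K=\C(S)$. The Albanese map of the generic fiber is birational, so $\C(X)$ is the function field of a torsor $Y$ under an abelian variety over $K$. Rational maps from smooth varieties to such torsors are morphisms. Hence $G$ acts on $Y$, compatibly with its action on $K$. Choose an ample line bundle $L$ on $Y$ whose class is $G$-invariant.

Let $K'/K$ be a finite Galois extension with $Y(K')\ne\emptyset$, and let $S'$ be the normalization of $S$ in $K'$. The abelian variety $Y_{K'}$ has good reduction at almost all prime divisors of $S'$. Let $\phi$ be the product of the orders of the geometric component groups of its N\'eron models at the remaining ones, and put
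$$N=2\,(L^g)\,|G|\,[K':K]\,\phi.$$

We may assume that $n$ is a power of a prime $\ell\nmid N$. Since $X$ is proper, $\alpha$ extends over every discrete valuation ring which contains $\C$ and whose fraction field contains $\C(X)$. In particular $\alpha\in\Br(Y)$. Lift it to $H^2(Y,\mu_n)$, average the lift over $G$, and apply Lemma \ref{l: lift}. We obtain a non-degenerate $G$-invariant lift $c$. Put $\beta=\beta(c)\in\Br(K)[n]$. Then $\alpha-\beta=[\A_c]$ has index dividing $n^g$. By naturality of $\A_c$ and the uniqueness in Proposition \ref{p: constant}, $\beta$ is $G$-invariant.

Let $Z\subset S$ be a prime divisor, and let $Z'\subset S'$ be a prime divisor above it. Proposition \ref{p: unramified} applies to $c_{K'}$ and the local ring of $Z'$. So $\beta_{K'}$ has zero residue along $Z'$. The ramification index and the residue degree of $Z'$ over $Z$ divide $[K':K]$, so they are prime to $\ell$. Hence $\beta$ has zero residue along $Z$. As $Z$ was arbitrary, $\beta\in\Br(S)$.

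For almost all $\ell$, the $\ell$-primary parts of $\Br(X)^G$ and $\Br(S)^G$ are those of the images of $T(X)^G$ and $T(S)^G$. We have just seen that $\ind(\alpha)$ divides $n^g\ind(\beta)$. So the last assertion follows from Lemma \ref{l: exponents}(3).
\end{proof}

\begin{cor}\label{c: towers}
Let $X=X_r\to\dots\to X_0=S$ be a sequence of morphisms of smooth projective complex varieties which are fibrations. Suppose that the geometric generic fiber of each one either is birational to an abelian variety, or has no nonzero regular $1$-forms or $2$-forms. Let $g$ be the sum of the dimensions of the fibers of the first kind. Then $e(X)\le g+e(S)$. In particular:
\begin{enumerate}
\item if $H^{2,0}(S)=0$, then $e(X)\le g$;
\item if $S$ is a surface, then $e(X)\le g+1$.
\end{enumerate}
In both cases $e(X)\le\dim X-1$, provided that $\dim S>0$.
\end{cor}
\begin{proof}
Apply Theorem \ref{t: ascent} or Lemma \ref{l: regular} at each step. Part (2) uses de Jong's theorem that period equals index on complex surfaces \cite{dJ04}.
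\end{proof}

\begin{rem}
The term $g$ cannot be lowered. Gabber's construction gives classes of period $\ell$ and index $\ell^g$, for every prime $\ell$, on the product of a suitable curve with $g$ very general elliptic curves (see \cite[Appendix]{CT02} and \cite{Hot22}).
\end{rem}

\section{Fibers of Kodaira Dimension Zero}
In this section we prove Theorem \ref{i: reduction}. The step that goes beyond Section 3 is the following.

\begin{thm}\label{t: kappa zero}
Let $X\to S$ be a fibration of smooth projective complex varieties whose geometric generic fiber $F$ has Kodaira dimension zero and admits a good minimal model. Then there are an integer $g\ge0$ and finitely many primitive symplectic complex varieties $W_j^0$ such that
$$g+\sum_j\dim W_j^0\le\dim F\qquad\text{and}\qquad e(X)\le e(S)+g+\sum_je(W_j^0).$$
If $S$ is a point, then $e(X)\le e(B)+\sum_je(W_j^0)$ for an abelian variety $B$ of dimension $g$.
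\end{thm}

The proof separates the factors of a finite cover of $F$. The abelian factor is handled by Theorem \ref{t: ascent}. Calabi--Yau factors carry no $2$-forms, and a symplectic factor contributes to $T(X)$ only if it does not vary over $S$. We apply results about complex varieties over $\overline{\C(S)}$ by choosing an abstract isomorphism of this field with $\C$.

\subsection{Symplectic Factors}
A normal projective variety $W$ is \emph{primitive symplectic} if $H^1(W,\OO_W)=0$ and the $2$-forms on its smooth locus are spanned by a symplectic form which extends to a resolution. It has a $\Q$-factorial terminalization \cite{BCHM10}, which is again primitive symplectic. For a variety with canonical singularities, the forms on the smooth locus are the same as the forms on a resolution \cite{GKKP11}. We simply call them forms on the variety.

\begin{thm}[\cite{Dru18}, \cite{GGK19}, {\cite[Theorem 1.5]{HP19}}]\label{t: BB}
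Let $F_0$ be a projective complex variety with terminal singularities and numerically trivial canonical class. There is a quasi-\'etale cover
$$A\times\prod_iZ_i\times\prod_jW_j\to F_0,$$
where $A$ is an abelian variety and the other factors have canonical singularities and the following properties. Each $Z_i$ has dimension at least $3$, and the algebra of forms on any quasi-\'etale cover of $Z_i$ is generated by a form of top degree. Each $W_j$ carries a symplectic form whose pullback generates the algebra of forms on any quasi-\'etale cover of $W_j$.
\end{thm}

In particular, the $W_j$ are primitive symplectic.

\begin{thm}[\cite{Nam06}, \cite{BL22}]\label{t: torelli}
Let $W$ be a $\Q$-factorial terminal primitive symplectic complex variety. Every small flat deformation of $W$ is locally trivial, and the period map from its Kuranishi space to $\mathbb P(H^2(W,\C))$ is a local embedding.
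\end{thm}

\begin{lem}\label{l: constant}
Let $\mathscr W\to S^\circ$ be a flat projective family over a smooth complex variety whose geometric generic fiber is $\Q$-factorial, terminal, and primitive symplectic. Let $\tilde{\mathscr W}\to\mathscr W$ be a simultaneous resolution. Suppose that the local system $H^2(\tilde{\mathscr W}_s,\C)$ has a nonzero flat section which is everywhere of type $(2,0)$. Then the geometric generic fiber is the base change of a primitive symplectic complex variety.
\end{lem}
\begin{proof}
A very general fiber $W=\mathscr W_s$ is isomorphic, as an abstract scheme, to the geometric generic fiber. So Theorem \ref{t: torelli} applies to $W$. Near $s$, the groups $H^2(\mathscr W_t,\C)$ form a local system. Since the fibers have rational singularities, it embeds in $H^2(\tilde{\mathscr W}_t,\C)$, and the two have the same one-dimensional $(2,0)$-part. The period map is therefore constant near $s$, and all nearby fibers are isomorphic to $W$. The scheme of isomorphisms between $\mathscr W$ and $W\times S^\circ$ is a countable union of schemes of finite type. One of them must dominate $S^\circ$.
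\end{proof}

\subsection{A Galois Cover}
\begin{proof}[Proof of Theorem \ref{t: kappa zero}]
Let $K=\C(S)$. Let $F_0$ be a good minimal model of $F$ over $\bar K$, so that $F_0$ is terminal and $K_{F_0}\sim_\Q0$. Let $F_1=A\times\prod Z_i\times\prod W_j$ be the cover given by Theorem \ref{t: BB}, and put $g=\dim A$. Let $J$ be the set of $j$ such that $W_j$ is birational to the base change of a primitive symplectic complex variety $W_j^0$.

\emph{Step 1: construction of the cover.} The cover $F_1$ is defined over a finite extension of $K$, and so gives a finite extension of $\C(X)$. Let $\C(X')$ be its Galois closure, with group $G$, and let $K'=\C(S')$ be the algebraic closure of $K$ in $\C(X')$. Here $X'$ and $S'$ are smooth projective models. Then $G$ preserves $K'$, and $K'^G=K$.

Every Galois conjugate of $F_0$ is again a terminal minimal model of $F$, so the natural birational map from it to $F_0$ is an isomorphism in codimension one. It follows that all conjugates of $F_1$, and hence their compositum, are unramified over $F_0$ in codimension one. Thus the geometric generic fiber of $X'\dashrightarrow S'$ is birational to a quasi-\'etale cover $F'$ of $F_1$.

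The fundamental group of the smooth locus of $F_1$ is the product of those of the factors. So $F'$ is in turn covered by a product $A''\times Q$, where $A''$ is isogenous to $A$ and $Q$ is a product of quasi-\'etale covers of the $Z_i$ and $W_j$. By Theorem \ref{t: BB}, all forms on $F'$ are pulled back from $F_1$. In particular, the Albanese variety of $F'$ is isogenous to $A$. The Albanese map of $F'$ is surjective with connected fibers, because $\kappa(F')=0$ \cite{Kaw81}. Its general fiber is dominated by $Q$, and so has no nonzero $1$-forms.

We may enlarge $K'$ to any finite Galois extension of $K$ without changing $F'$. So assume that the following are all defined over $K'$: the maps $F'\to W_j$, a $\Q$-factorial terminalization of each $W_j$, a resolution of this terminalization, and the birational maps to $W_j^0$ for $j\in J$.

Let $B\to S'$ be a smooth projective model of the Albanese torsor of the generic fiber of $X'$. We may assume that $X'\to B\to S'$ are morphisms. The group $G$ preserves $\C(B)\subset\C(X')$. We also have a rational map
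\begin{equation}\label{e: dominant}
X'\dashrightarrow B\times\prod_{j\in J}W_j^0.
\end{equation}
It is dominant, as one sees by pulling back to $A''\times Q$. For $j\in J$, let $\omega_j\in H^{2,0}(X')$ be the pullback of the symplectic form on $W_j^0$.

\emph{Step 2: we have}
\begin{equation}\label{e: forms}
H^{2,0}(X')=H^{2,0}(B)\oplus\bigoplus_{j\in J}\C\,\omega_j.
\end{equation}
The sum is direct because \eqref{e: dominant} is dominant. After blowing up $X'$, choose a dense open subset $S^\circ\subset S'$ over which $X'$, $B$, and the resolutions of the $W_j$ give smooth projective families, with morphisms from the first family to the others. The second rational cohomology of each family is a semisimple variation of Hodge structure. In each one, take the sum of the simple subvariations with nonzero $(2,0)$-part, and call the results $\mathbb T$, $\mathbb T_B$, and $\mathbb T_j$. By Step 1, the pullback
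$$\mathbb T_B\oplus\bigoplus_j\mathbb T_j\to\mathbb T$$
is an isomorphism on $(2,0)$-parts. Hence it is an isomorphism.

A form $\omega\in H^{2,0}(X')$ defines a flat section of $\mathbb T\otimes\C$ of type $(2,0)$. Its component in each $\mathbb T_j\otimes\C$ is again flat of type $(2,0)$. For $j\notin J$ this component is zero, by Lemma \ref{l: constant}. For $j\in J$ it is a constant multiple of the section defined by $\omega_j$. After subtracting these multiples, the restriction of $\omega$ to a general fiber over $S'$ is pulled back from the Albanese variety. So $\omega$ vanishes on the general fiber of $X'\to B$. By Lemma \ref{l: regular} it comes from $B$, which proves \eqref{e: forms}.

\emph{Step 3: the span of the $\omega_j$ is $G$-stable.} Let $\omega=\eta+\sum a_j\omega_j$ with $\eta\in H^{2,0}(B)$. Since \eqref{e: dominant} is dominant, the rank of $\omega$ at a general point is
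$$\mathrm{rank}(\eta)+\sum_{a_j\ne0}\dim W_j^0,$$
while the generic rank of its restriction to a general fiber of $X'\to B$ is $\sum_{a_j\ne0}\dim W_j^0$. So the span of the $\omega_j$ consists exactly of the forms for which these two ranks agree. This condition is preserved by $G$.

\emph{Step 4: conclusion.} Let $P\subset T(X')$ be the sum of the pullbacks of the spaces $T(\tilde W_j^0)$, for $j\in J$, where $\tilde W_j^0$ is a resolution of $W_j^0$. By Steps 2 and 3, $T(X')=T(B)\oplus P$, and both summands are $G$-stable. Hence $T(X')^G\subset T(B)^G+P$. Lemma \ref{l: exponents} gives
$$e(X)=e(X',T(X')^G)\le e(B,T(B)^G)+\sum_{j\in J}e(W_j^0).$$
By Theorem \ref{t: ascent} applied to $B\to S'$, we have
$$e(B,T(B)^G)=e(B/G)\le g+e(S'/G)=g+e(S).$$
If $S$ is a point, then $B$ is an abelian variety, and we use $e(B,T(B)^G)\le e(B)$ instead.
\end{proof}

\subsection{The Reduction}
\begin{thm}\label{t: reduction}
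Assume that non-uniruled smooth projective complex varieties of dimension at most $d$ have good minimal models. If $e(X)\le\dim X-1$ for all varieties of general type, abelian varieties, and primitive symplectic varieties with $1\le\dim X\le d$, then the same holds for all smooth projective complex varieties with $1\le\dim X\le d$.
\end{thm}
\begin{proof}
We argue by induction on $\dim X$, and we may assume that $X$ is not of general type.

Suppose that $X$ is uniruled. After blowing up, its maximal rationally connected fibration is a morphism $X\to S$ with $\dim S<\dim X$. Rationally connected varieties have no nonzero holomorphic forms of positive degree. So Lemma \ref{l: regular} gives $e(X)\le e(S)$, which suffices.

Otherwise $0\le\kappa(X)<\dim X$, and we apply Theorem \ref{t: kappa zero} to the Iitaka fibration $X\to S$. If $\dim S>0$, induction gives
$$e(X)\le(\dim S-1)+g+\sum_j\dim W_j^0\le\dim X-1.$$
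If $S$ is a point, then $e(X)\le e(B)+\sum_je(W_j^0)$, where the dimensions of $B$ and the $W_j^0$ add up to at most $\dim X$. Each of these varieties contributes at most its dimension minus one, or zero if it is a point. So again $e(X)\le\dim X-1$.
\end{proof}

\begin{cor}\label{c: low}
The inequality $e(X)\le\dim X-1$ holds for the following smooth projective complex varieties:
\begin{enumerate}
\item fourfolds of Kodaira dimension $1$ or $2$, and fivefolds of Kodaira dimension $2$;
\item fourfolds which are uniruled or have Kodaira dimension $3$, and which do not dominate a threefold of general type.
\end{enumerate}
\end{cor}
\begin{proof}
Non-uniruled varieties of dimension at most $3$ have good minimal models (see \cite{Kol92}). In each case, run the induction of Theorem \ref{t: reduction} starting from $X$. Every base, and every fiber of Kodaira dimension zero, that occurs has dimension at most $3$. No threefold of general type occurs. So the only cases of the inequality that are needed are curves, surfaces, and abelian threefolds. Curves have trivial Brauer group, surfaces satisfy $e\le1$ by \cite{dJ04}, and abelian threefolds satisfy $e\le2$ by \cite{HP24}.
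\end{proof}

\begin{thebibliography}{BCHM10}
\bibitem[BL22]{BL22} B. Bakker and C. Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. \textbf{790} (2022).
\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).
\bibitem[BLR90]{BLR90} S. Bosch, W. L\"utkebohmert, and M. Raynaud, \emph{N\'eron Models}, Springer, 1990.
\bibitem[Bri13]{Bri13} M. Brion, \emph{Homogeneous projective bundles over abelian varieties}, Algebra Number Theory \textbf{7} (2013).
\bibitem[Cla04]{Cla04} P. L. Clark, \emph{Period-index problems in WC-groups II: abelian varieties}, preprint, 2004.
\bibitem[CT02]{CT02} J.-L. Colliot-Th\'el\`ene, \emph{Exposant et indice d'alg\`ebres simples centrales non ramifi\'ees}, with an appendix by O. Gabber, Enseign. Math. \textbf{48} (2002).
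\bibitem[CTS21]{CTS21} J.-L. Colliot-Th\'el\`ene and A. Skorobogatov, \emph{The Brauer--Grothendieck Group}, Springer, 2021.
\bibitem[dJ04]{dJ04} A. J. de Jong, \emph{The period-index problem for the Brauer group of an algebraic surface}, Duke Math. J. \textbf{123} (2004).
\bibitem[dJP22]{dJP22} A. J. de Jong and A. Perry, \emph{The period-index problem and Hodge theory}, preprint, 2022.
\bibitem[Dru18]{Dru18} S. Druel, \emph{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. \textbf{211} (2018).
\bibitem[EN83]{EN83} G. Elencwajg and M. S. Narasimhan, \emph{Projective bundles on a complex torus}, J. Reine Angew. Math. \textbf{340} (1983).
\bibitem[GGK19]{GGK19} D. Greb, H. Guenancia, and S. Kebekus, \emph{Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups}, Geom. Topol. \textbf{23} (2019).
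\bibitem[GKKP11]{GKKP11} D. Greb, S. Kebekus, S. Kov\'acs, and T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011).
\bibitem[H\"oP19]{HP19} A. H\"oring and T. Peternell, \emph{Algebraic integrability of foliations with numerically trivial canonical bundle}, Invent. Math. \textbf{216} (2019).
\bibitem[Hot22]{Hot22} J. Hotchkiss, \emph{Hodge theory of twisted derived categories and the period-index problem}, arXiv:2212.10638.
\bibitem[HP24]{HP24} J. Hotchkiss and A. Perry, \emph{The period-index conjecture for abelian threefolds and Donaldson--Thomas theory}, arXiv:2405.03315.
\bibitem[How73]{How73} R. Howe, \emph{On the character of Weil's representation}, Trans. Amer. Math. Soc. \textbf{177} (1973).
\bibitem[Huy24]{Huy24} D. Huybrechts, \emph{The period-index problem for hyperk\"ahler manifolds}, preprint, 2024.
\bibitem[HM25]{HM25} D. Huybrechts and D. Mattei, \emph{Splitting unramified Brauer classes by abelian torsors and the period-index problem}, Math. Ann. (2025).
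\bibitem[Kaw81]{Kaw81} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981).
\bibitem[Kol92]{Kol92} J. Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds}, Ast\'erisque \textbf{211} (1992).
\bibitem[Lan26]{Lan26} T. Lane, \emph{Twisted derived equivalences between abelian varieties}, arXiv:2601.16871.
\bibitem[Nam06]{Nam06} Y. Namikawa, \emph{On deformations of $\Q$-factorial symplectic varieties}, J. Reine Angew. Math. \textbf{599} (2006).
\bibitem[O'N02]{ON02} C. O'Neil, \emph{The period-index obstruction for elliptic curves}, J. Number Theory \textbf{95} (2002).
\bibitem[Pol12]{Pol12} A. Polishchuk, \emph{Lagrangian-invariant sheaves and functors for abelian varieties}, in Derived Categories in Algebraic Geometry, Eur. Math. Soc., 2012.
\end{thebibliography}
\end{document}
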